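\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\vd}{\,\mathrm{d}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\setlist[itemize]{leftmargin=0pt,itemindent=1em,itemsep=\smallskipamount,label={$\star$}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
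\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Sensitivity of the generalised parabolic Anderson model:\\ an Omega lemma without loss of a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pathwise theories solve the generalised parabolic Anderson model $\partial_tu=\Delta u+f(u)\xi$ on the two-dimensional torus when $f$ has two derivatives. With fewer, uniqueness fails for some enhanced noises. We prove that for the white noise, $\gamma>1$ derivatives are almost surely enough. Simultaneously for all the initial conditions that avoid the zeros of $f$, the solution is unique and global, and the flow is of class $\cC^{\gamma'}$ with $\gamma'$ arbitrarily close to~$\gamma$. As the noise does not depend on time, the role of stochastic calculus is played by a martingale indexed by the scales.
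\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The flow of an ordinary differential equation is as regular as its vector field. The same holds for an Itô equation, up to an arbitrarily small loss \cite{kunita}. The theory of rough paths~\cite{lyons} handles many more drivers, but asks more of the vector field. For a driver of finite $p$-variation with $2\leq p<3$, uniqueness may fail when the vector field has fewer than $p$ derivatives \cite{davie-rough}. In the regularity theorem of L.~Coutin and A.~Lejay~\cite{coutin-lejay}, the Itô map has at least one derivative less than the vector field. These authors trace the loss to the \emph{Omega lemma}, which gives the regularity of the composition operator $y\mapsto f(y)$ on spaces of controlled paths.

One would like to know whether this derivative is really lost for the random drivers for which the pathwise theories were built. The question is most acute for singular stochastic PDE that lie outside the reach of Itô calculus, since the pathwise theories are then the only ones available. The basic example is the \emph{generalised parabolic Anderson model} (gPAM)
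\begin{equation}\label{eq:gpam}
\partial_tu=\Delta u+f(u)\xi\quad\text{on }\RR_+\times\TT^2,
\end{equation}
where $\xi$ is a white noise in space which does not depend on time. It is the counterpart of a rough differential equation with $p$ slightly above $2$. It is understood as the limit of
\begin{equation}\label{eq:gpam-m}
\partial_tu=\Delta u+f(u)\xi_m-c_mf'(u)f(u),
\end{equation}
where $\xi_m$ is a smooth approximation of $\xi$ and the constants $c_m$ diverge.

The closest earlier results are the following ones.
\begin{itemize}
\item Local well-posedness of \eqref{eq:gpam} is due to M.~Hairer \cite{hairer} and to M.~Gubinelli, P.~Imkeller and N.~Perkowski \cite{gip}. The latter need slightly more than two derivatives of $f$. M.~Hairer and C.~Labbé \cite{hairer-labbe} solved the linear equation by a change of unknown.

\item Global solutions were obtained for $f$ with two bounded derivatives in \cites{}\cite{cfw,szz}. On the whole plane, \cite{szz-plane} proves existence in the same class, and uniqueness when $f''$ is Lipschitz. For smooth coefficients, the recent articles \cite{esquivel,sauer} cover the whole subcritical regime.

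\item For regular coefficients, differentiability with respect to the noise or the model is studied in \cite{cfg,kalinichenko}, and invariant manifolds in \cite{ghani}.

\item For differential equations driven by a fractional Brownian motion, T.~Matsuda and A.~Mayorcas \cite{matsuda} proved pathwise uniqueness below the rough path threshold, for elliptic coefficients and a fixed starting point. Like the results on irregular drifts in \cite{davie-sde,butkovsky,dareiotis}, their proof relies on a filtration in time.

\item R.~Catellier and F.~Harang \cite{catellier-harang} treated irregular $f$ for a spatial noise that is regular enough to need no renormalisation. They add to the equation a second noise, which depends on time only.
\end{itemize}
We know of no uniqueness result for \eqref{eq:gpam} which covers $f$ of class $\cC^\gamma$ for some $\gamma<2$.

In this article, $f$ is bounded and of class $\cC^\gamma$ with $\gamma>1$, and the initial condition avoids the zeros of $f$. The last condition is void when $f$ does not vanish.
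\begin{itemize}
\item We prove that almost surely, \eqref{eq:gpam} has a unique global solution for every initial condition (Theorem~\ref{thm:wellposed}). The null set does not depend on the initial condition, and no measurability is required of the competing solutions. Hence well-posedness holds as soon as the counterterm $f'f$ is Hölder continuous. For $\gamma<2$, this is false for general enhanced noises (Remark~\ref{rem:counter}).

\item We show that the solution is stable with respect to all the data, and that it is the limit of the solutions of \eqref{eq:gpam-m} (Corollary~\ref{cor:approx}).

\item We establish an Omega lemma that holds along the solutions with an arbitrarily small loss (Proposition~\ref{prop:omega}). The flow is then of class $\cC^{\gamma'}$ with $\gamma'$ arbitrarily close to $\gamma$ (Theorem~\ref{thm:flow}). This is the analogue of Kunita's theorem for gPAM.

\item We give a method of regularisation by noise which needs no filtration in time. The nonlinearity, averaged over the frequencies above $2^m$, is a martingale in $m$. Its increments are small in a negative norm by Gaussian concentration. This holds uniformly over all the solutions of the averaged equation, because these form a set of small metric entropy. The entropy bound comes in turn from the estimates at the previous scales.
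\end{itemize}

Several ingredients are borrowed. Effective equations indexed by a scale go back to the renormalisation group (see \cite{duch}, and \cite{barashkov} for a filtration in scales). Lemma~\ref{lem:subst} is a spatial version of the nonlinear Young integral of \cite{catellier-gubinelli}. The covering argument of Lemma~\ref{lem:entropy} comes from the theory of exponential attractors \cite{emz}. The comparison with constant initial conditions is taken from \cite{esquivel}, and the use of the converse of Taylor's theorem from \cite{coutin-lejay}.

We do not treat the case $\gamma\leq1$, nor initial conditions that meet the zeros of $f$. Our null set depends on $f$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notations}

We fix an integer $n\geq1$ and
\begin{equation*}
\gamma=n+\epsilon,\qquad 0<\epsilon<1,\qquad 0<\kappa\leq\epsilon/30,\qquad \gamma':=\gamma-28\kappa>n.
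\end{equation*}
Functions on $\TT^2=(\RR/2\pi\mathbb Z)^2$ are seen as periodic functions on $\RR^2$. We write $P_t:=e^{t\Delta}$ and $(\cI g)_t:=\int_0^tP_{t-s}g_s\vd s$.

For a non-integer $s>0$, $\cC^s$ is the space of bounded Hölder functions of order $s$, with norm $\nrm{\cdot}_s\geq\nrm{\cdot}_\infty$. For $s<0$, it is the Besov space $B^s_{\infty,\infty}$ with the norm $\nrm{g}_s:=\sup_{0<r\leq1}r^{-s/2}\nrm{P_rg}_\infty$. We set $\nrm{h}_{C^1}:=\nrm{h}_\infty+\nrm{\nabla h}_\infty$. Between Banach spaces, the class $\cC^s$ refers to Fréchet derivatives.

We use the following classical facts \cite{bcd}. The product is continuous from $\cC^s\times\cC^{s'}$ to $\cC^s$ when $s\leq s'$ and $s+s'>0$. For $s\leq s'$ and $r\leq1$, $\nrm{P_rg}_{s'}\lesssim r^{(s-s')/2}\nrm{g}_s$. The gradient lowers the regularity by one and $(1-\Delta)^{-1}$ raises it by two.

If $g,\tilde g$ stay in a bounded set of $\cC^\epsilon(\RR)$ and $U,\tilde U$ in a bounded set of $\cC^{1/2}$, then $g(U)$ and $\tilde g(\tilde U)$ are bounded in $\cC^{\epsilon/2}$. By interpolation,
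\begin{equation}\label{eq:comp}
\nrm{g(U)-\tilde g(\tilde U)}_{2\kappa}\lesssim\bigl(\nrm{g-\tilde g}_\infty+\nrm{U-\tilde U}_\infty^\epsilon\bigr)^{1-4\kappa/\epsilon}.
\end{equation}

For $0<t\leq1$, we use the rescaled norms $\nrm{g}_{s,t}:=\nrm{g(\sqrt t\,\cdot)}_s$. Differences of solutions and source terms are respectively measured with
\begin{equation*}
\ang{w}_t:=\nrm{w}_{1+2\kappa,t},\qquad
[g]_t:=t\nrm{g}_{-1+3\kappa,t}=t^{\frac{1+3\kappa}2}\sup_{0<r\leq t}r^{\frac{1-3\kappa}2}\nrm{P_rg}_\infty.
\end{equation*}
Thus $\ang{w}_t$ is equivalent to $\nrm{w}_\infty+\sqrt t\nrm{\nabla w}_{2\kappa,t}$, the function $t\mapsto t^{-\kappa}[g]_t$ is non-decreasing, and
\begin{equation}\label{eq:norms}
[g]_t\leq t\nrm{g}_\infty,\qquad [g]_t\leq t\nrm{g}_{-\kappa,t}\leq t^{1-\kappa/2}\nrm{g}_{-\kappa},\qquad [g]_t\leq\sqrt t\,\nrm{g}_{-1+3\kappa}.
\end{equation}

\begin{lemma}\label{lem:norms}
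Let $\eta>0$. Uniformly in $0<t\leq1$,
\begin{gather}
[gw]_t\lesssim[g]_t\ang{w}_t,\qquad [g\cdot\nabla w]_t\lesssim t^{\frac{1-\kappa}2}\nrm{g}_{-\kappa}\ang{w}_t,\label{eq:prod}\\
\ang{P_tw}_t\lesssim\nrm{w}_\infty,\qquad \ang{(\cI g)_t}_t\lesssim t^\eta\sup_{s\leq t}s^{-\eta}[g_s]_s.\label{eq:schauder}
\end{gather}
\end{lemma}

\begin{proof}
The first three inequalities follow by scaling from the case $t=1$. For $s\leq t/4$, we have $\ang{P_{t-s}g_s}_t\lesssim\nrm{P_sg_s}_\infty\leq s^{-1}[g_s]_s$. For $t/4\leq s<t$, the norms at scales $s$ and $t$ are equivalent, so that $\ang{P_{t-s}g_s}_t\lesssim(1-s/t)^{-1+\kappa/2}t^{-1}[g_s]_s$. It remains to integrate in $s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The fixed point problem}

For $m\geq0$, let $\xi_m$ be the projection of $\xi$ on the Fourier modes $|k|\leq2^m$. We set $\cF_m:=\sigma(\xi_m)$, $\ell_m:=2^{-m}$ and
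\begin{gather*}
X:=(1-\Delta)^{-1}\xi,\qquad X_m:=(1-\Delta)^{-1}\xi_m,\qquad Y_m:=X_{m+1}-X_m,\\
c_m:=\EE|\nabla X_m(0)|^2\lesssim1+m,\qquad Z_m:=|\nabla X_m|^2-c_m.
\end{gather*}
It is classical that almost surely
\begin{equation}\label{eq:noise}
(X_m,Z_m)\longrightarrow(X,Z)\quad\text{in }\cC^{1-\kappa}\times\cC^{-\kappa}
\end{equation}
for some distribution $Z$. Indeed, $X_m$ and $Z_m$ are martingales of stationary fields in the first and second Wiener chaos. Their Fourier coefficients have variances $O(|k|^{-4})$ and $O(|k|^{-2}\log|k|)$, uniformly in $m$. By hypercontractivity, the pair is bounded in $L^q(\PP;B^{1-\kappa/2}_{q,q}\times B^{-\kappa/2}_{q,q})$ for all finite $q$. The martingale convergence theorem and the Besov embedding give \eqref{eq:noise}. The pair $(X,Z)$ is the \emph{enhanced noise}.

Let $f\in\cC^\gamma(\RR)$. Our initial conditions belong to the open set
\begin{equation*}
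\cO:=\{u_0\in\cC^{1-\kappa}(\TT^2)\mid f(u_0(x))\neq0\text{ for all }x\}.
\end{equation*}
Such a function takes its values in one connected component $J$ of $\{f\neq0\}$. There are countably many components, so we may fix $J$. A solution to $\Psi'=f(\Psi)$ with $\Psi(0)\in J$ is a diffeomorphism from $\RR$ onto $J$, locally of class $\cC^{\gamma+1}$. We set
\begin{equation*}
a:=f'\circ\Psi\in\cC^{\gamma-1}(\RR),\quad\text{so that}\quad\Psi''=a\Psi'.
\end{equation*}
By the chain rule, $u=\Psi(X_m+v)$ solves \eqref{eq:gpam-m} if and only if
\begin{equation*}
(\partial_t-\Delta)v=X_m+a(X_m+v)\bigl(|\nabla X_m+\nabla v|^2-c_m\bigr).
\end{equation*}
This leads us to consider
\begin{equation}\label{eq:fixed}
v_t=P_tv_0+\cI\bigl(X+N(v)\bigr)_t,\qquad N(h):=a(X+h)\bigl(Z+2\nabla X\cdot\nabla h+|\nabla h|^2\bigr).
\end{equation}
For any data $(a,X,Z)\in\cC^\epsilon\times\cC^{1-\kappa}\times\cC^{-\kappa}$, the map $N$ is continuous from $\cC^{1+2\kappa}$ to $\cC^{-\kappa}$, by~\eqref{eq:comp}. In general it is only Hölder continuous.

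\begin{definition}
A \emph{solution} to \eqref{eq:fixed} on $[0,T]$ with initial condition $v_0\in\cC^{1-\kappa}$ is a continuous path $v:(0,T]\to\cC^{1+2\kappa}$ which satisfies \eqref{eq:fixed} and for which $\nrm{v_t}_{1-\kappa}+t^{3\kappa/2}\nrm{v_t}_{1+2\kappa}$ is bounded. A solution to gPAM with initial condition $u_0\in\cO$ is a function $u=\Psi(X+v)$, where $v$ is a solution to \eqref{eq:fixed} with $v_0=\Psi^{-1}(u_0)-X$.
\end{definition}

Corollary~\ref{cor:approx} will show that this defines the limit of \eqref{eq:gpam-m}, as in the usual theories.

\begin{lemma}\label{lem:local}
Consider any data with $\nrm{X}_{1-\kappa}$, $\nrm{Z}_{-\kappa}$, $\nrm{v_0}_{1-\kappa}\leq R$. There are $R_1$, depending on $R$, and $T_0\in(0,1]$, depending on $R$ and on an upper bound for $\nrm{a}_\epsilon$, such that \eqref{eq:fixed} has a solution on $[0,T_0]$. For $t\leq T_0$, every solution satisfies $\nrm{v_t-P_tv_0}_{1+2\kappa}\leq1$ and
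\begin{equation}\label{eq:adm}
\nrm{v_t}_{1-\kappa}+t^{3\kappa/2}\nrm{v_t}_{1+2\kappa}\leq R_1.
\end{equation}
\end{lemma}

\begin{proof}
The bound $\nrm{v_t-P_tv_0}_{1+2\kappa}\leq1$ implies \eqref{eq:adm} for a suitable $R_1$. In turn, \eqref{eq:adm} gives $\nrm{N(v_t)}_{-\kappa}\lesssim t^{-3\kappa}$. Hence $\nrm{\cI(X+N(v))_t}_{3/2}\lesssim t^{1/8}$, and these integrals are equicontinuous in time with values in $\cC^{1+2\kappa}$. For small $T_0$, a continuity argument gives the bounds. Schauder's fixed point theorem gives existence.
\end{proof}

\begin{remark}\label{rem:counter}
For $\gamma=1+\epsilon<2$, uniqueness may fail. Take $f(u)=1+u|u|^\epsilon$ near $0$ and $\Psi(0)=0$, so that $a(z)$ is of order $|z|^\epsilon$ near $0$. For $(X,Z)=(0,1)$, every solution to $\dot v=a(v)$ solves \eqref{eq:fixed}, and infinitely many of them start from $0$. This enhanced noise is the limit of the smooth pairs $(h_k,|\nabla h_k|^2)$ with $h_k=\sqrt2k^{-1}\sin(kx_1)$. So the results below must use the law of the noise, and not only its regularity.
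\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The substitution lemma}\label{sec:subst}

The next lemma reduces the study of arbitrary perturbations to that of \emph{constant} ones.

\begin{lemma}\label{lem:subst}
Let $F(x,z)$ and $\partial_zF(x,z)$ be locally Hölder continuous on $\TT^2\times\RR$. For $w\in\cC^{1+2\kappa}$ and $0<t\leq1$,
\begin{equation*}
[F(\cdot,w(\cdot))-F(\cdot,0)]_t\leq C\ang{w}_t\sup_{|z|\leq\nrm{w}_\infty}[\partial_zF(\cdot,z)]_t,
\end{equation*}
where $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
By scaling, we work on $\RR^2$ with $t=1$. Let $K$ be the above supremum. Set $G(\cdot,z):=(1-\Delta)^{-1}(F(\cdot,z)-F(\cdot,0))$ and $b:=\nabla_xG$. Then $G(\cdot,0)=0$ and $\nrm{\partial_zG(\cdot,z)}_{1+3\kappa}\lesssim K$ for $|z|\leq\nrm{w}_\infty$. By the chain rule,
\begin{equation*}
F(\cdot,w)-F(\cdot,0)=G(\cdot,w)+\partial_zb(\cdot,w)\cdot\nabla w-\dv\bigl(b(\cdot,w)\bigr).
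\end{equation*}
The first two terms and $b(\cdot,w)$ are bounded by $CK\nrm{w}_{C^1}$. Moreover,
\begin{equation*}
|b(x,w(x))-b(y,w(y))|\lesssim K|w(x)-w(y)|+K\nrm{w}_\infty|x-y|^{3\kappa}.
\end{equation*}
Hence $\nrm{b(\cdot,w)}_{3\kappa}\lesssim K\nrm{w}_{C^1}$, and the same bound holds for its divergence in $\cC^{-1+3\kappa}$.
\end{proof}

We now fix an integer $R$. We denote by $B_R$ the closed ball of radius $R$ in $\cC^{1-\kappa}$, and we set
\begin{equation*}
\sE_m:=\{\nrm{X_k}_{1-\kappa}\leq R\text{ and }\nrm{Z_k}_{-\kappa}\leq R\text{ for all }k\leq m\}\in\cF_m,\qquad\sE:=\bigcap_m\sE_m.
\end{equation*}
By \eqref{eq:noise}, almost surely $\sE$ occurs for all large $R$. Up to time $T_0$, the solutions starting in $B_R$ only involve the values of $a$ on $[-2R-1,2R+1]$. For all the local statements, we may therefore \emph{assume that $a$ is periodic}, after decreasing $T_0$. The constants hidden in $\lesssim$ may depend on $R$, $a$, $\gamma$ and $\kappa$. They do not depend on $m$, $t$, $v_0$ or the realisation of the noise.

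We average the nonlinearity over the high frequencies. Let $a_m(z):=\EE\,a(z+X(0)-X_m(0))$. This is the convolution of $a$ with a Gaussian density whose variance is of order $\ell_m^2$. Thus, for $0\leq j\leq n+3$,
\begin{equation}\label{eq:am}
\nrm{a_m^{(j)}}_\infty\lesssim\ell_m^{\beta_j-1}\quad\text{with}\quad\beta_j:=\min\{1,\gamma-j\}.
\end{equation}
Note that $\beta_0=1$, $\beta_j\geq\epsilon$ for $j\leq n$, and $\beta_{j+1}\geq\beta_j-1$. We define
\begin{equation*}
N_m^{(j)}(h):=a_m^{(j)}(X_m+h)\bigl(|\nabla X_m+\nabla h|^2-c_m\bigr),\qquad D_m^{(j)}:=N_{m+1}^{(j)}-N_m^{(j)}.
\end{equation*}
We drop the index $j$ when it is $0$, and we set $N_\infty:=N$. For a real number $z$, we have $\partial_zN^{(j)}_m(h+z)=N^{(j+1)}_m(h+z)$. By \eqref{eq:comp} and \eqref{eq:noise},
\begin{equation}\label{eq:Nconv}
N_m(h_m)\to N(h)\text{ in }\cC^{-\kappa}\quad\text{whenever }h_m\to h\text{ in }\cC^{1+2\kappa}.
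\end{equation}
On $\sE$, Bernstein's inequalities give $\nrm{\nabla X_m}_\infty\lesssim\ell_m^{-\kappa}$ and $\nrm{Y_m}_\infty\lesssim\ell_m^{1-\kappa}$. In particular,
\begin{equation}\label{eq:crude}
\nrm{N_m^{(j)}(h)}_\infty+\nrm{D_m^{(j)}(h)}_\infty\lesssim\ell_m^{\beta_j-1}\bigl(\ell_m^{-2\kappa}+\nrm{\nabla h}_\infty^2\bigr).
\end{equation}

On $\sE_m$ and for $v_0\in B_R$, we denote by $v^m=v^m(v_0)$ the solution on $[0,T_0]$ to
\begin{equation}\label{eq:vm}
v^m_t=P_tv_0+\cI\bigl(X_m+N_m(v^m)\bigr)_t.
\end{equation}
It exists and satisfies \eqref{eq:adm} by Lemma~\ref{lem:local}. As $a_m$ is smooth, $N_m$ is Lipschitz from $C^1$ to $L^\infty$ on the set defined by \eqref{eq:adm}, with constant $C_mt^{-3\kappa}$. By the singular Gronwall lemma, $v^m$ is unique, and $v_t^m\in C^1$ depends continuously on $t>0$, on $X_m$ and on $v_0\in(B_R,\nrm{\cdot}_\infty)$. In particular, $v^m$ is $\cF_m$-measurable.

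\begin{definition}
A continuous path $v:(0,T]\to\cC^{1+2\kappa}$ is \emph{admissible} if it satisfies \eqref{eq:adm}. It is \emph{$m$-good} if moreover
\begin{equation*}
\sup_{z\in\RR}[N_m^{(1)}(v_t+z)]_t\leq t^\kappa\quad\text{for all }t\leq T.
\end{equation*}
It is \emph{$\infty$-good} if it is $m$-good for every integer $m$.
\end{definition}

These properties pass from $v$ to $v_{t_0+\cdot}$, since $t\mapsto t^{-\kappa}[g]_t$ is non-decreasing. In the next statement, only one of the two paths has to be good.

\begin{proposition}\label{prop:stab}
There is a deterministic $T_1\in(0,T_0]$ such that the following holds on $\sE$, for $T\leq T_1$ and $m\leq\infty$. Let $v$ be $m$-good and $\tilde v$ be admissible. Assume that $w:=\tilde v-v$ satisfies
\begin{equation*}
w_t=P_tw_0+\cI\bigl(N_m(\tilde v)-N_m(v)+e\bigr)_t,
\end{equation*}
and set $\delta:=\nrm{w_0}_\infty+\sup_{t\leq T}t^{-\kappa}[e_t]_t$. Then $\ang{w_t}_t\lesssim\delta$ and $\ang{w_t-P_tw_0}_t\lesssim t^\kappa\delta$.
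\end{proposition}

\begin{proof}
Let $m<\infty$, $U:=X_m+v_t$ and $F(\cdot,z):=N_m(v_t+z)$. Then
\begin{equation}\label{eq:split}
N_m(v_t+w_t)-N_m(v_t)=F(\cdot,w_t)-F(\cdot,0)+a_m(U+w_t)(2\nabla U+\nabla w_t)\cdot\nabla w_t.
\end{equation}
Since $U$ and $w_t$ are bounded in $\cC^{1-\kappa}$, the factor $a_m(U+w_t)(2\nabla U+\nabla w_t)$ is bounded in $\cC^{-\kappa}$. Lemma~\ref{lem:subst} and \eqref{eq:prod} give
\begin{equation*}
[N_m(\tilde v_t)-N_m(v_t)]_t\lesssim t^\kappa\ang{w_t}_t.
\end{equation*}
This extends to $m=\infty$ by \eqref{eq:Nconv}. The quantity $W:=\sup_{t\leq T}\ang{w_t}_t$ is finite by \eqref{eq:adm}. From \eqref{eq:schauder}, we get $\ang{w_t-P_tw_0}_t\lesssim t^\kappa(W+\delta)$, and then $W\lesssim\delta+T^\kappa W$. We conclude by choosing $T_1$ small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The averaging lemma}

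Our aim is now to construct an $\infty$-good solution for every initial condition. We first show that in a negative norm, $D_m^{(j)}(h)$ is smaller than the bound \eqref{eq:crude} by a factor close to $\ell_m$.

\begin{lemma}\label{lem:conc}
Let $h$ be an $\cF_m$-measurable function of class $C^1$ with $\nrm{\nabla h}_\infty\lesssim\ell_m^{-3\kappa}$. For $j\leq n+2$ and $\lambda\geq1$,
\begin{equation*}
\PP\Bigl(\sE\cap\Bigl\{\sup_{z\in\RR}\nrm{D_m^{(j)}(h+z)}_{-1+3\kappa}>C\lambda\ell_m^{\beta_j-9\kappa}\Bigr\}\Bigr)\leq C\ell_m^{-5}e^{-\lambda^2}.
\end{equation*}
\end{lemma}

\begin{proof}
We write $\ell:=\ell_m$, $Y:=Y_m$ and $H:=X_m+h+z$. We condition on $\cF_m$, on the event~$\sE_m$. Recall that $Y$ is independent of $\cF_m$.

\smallskip\noindent I) Choose $\rho=C\ell^{-3\kappa}$ so that $\nrm{\nabla H}_\infty+\sqrt{c_{m+1}}\leq\rho$ on $\sE_m$ and $\nrm{\nabla Y}_\infty\leq\rho$ on $\sE$. Let $\chi$ be the projection of $\RR^2$ onto the centred disc of radius $\rho$. It is odd and $1$-Lipschitz. On $\sE$, the function $D_m^{(j)}(h+z)$ is equal to
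\begin{equation*}
\tilde D:=a_{m+1}^{(j)}(H+Y)\bigl(|\nabla H+\chi(\nabla Y)|^2-c_{m+1}\bigr)-a_m^{(j)}(H)\bigl(|\nabla H|^2-c_m\bigr).
\end{equation*}
By stationarity, the Gaussian variables $Y(x)$ and $\nabla Y(x)$ are independent. Besides, $\EE\,a_{m+1}(\cdot+Y(x))=a_m$ and $\EE|\nabla Y(x)|^2=c_{m+1}-c_m\lesssim1$. Therefore
\begin{equation*}
\EE[\tilde D(x)\mid\cF_m]=a_m^{(j)}(H(x))\,\EE\bigl[|\chi(\nabla Y(x))|^2-|\nabla Y(x)|^2\bigr].
\end{equation*}
The last expectation decays faster than any power of $\rho$. Hence this conditional mean is $O(\ell^{\beta_j})$.

\smallskip\noindent II) The field $Y$ is a linear function of a standard Gaussian vector $\zeta$, with $\nrm{Y}_{L^2}\leq\ell^2|\zeta|$ and $\nrm{\nabla Y}_{L^2}\leq\ell|\zeta|$. For $r\leq1$, the heat kernel at time $r$ has norm $O(r^{-1/2})$ in $L^2(\TT^2)$. By \eqref{eq:am} and the Cauchy--Schwarz inequality, $P_r\tilde D(x)$ is a Lipschitz function of $\zeta$ with constant
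\begin{equation*}
L\lesssim r^{-1/2}\bigl(\ell^{\beta_j-2}\rho^2\ell^2+\ell^{\beta_j-1}\rho\,\ell\bigr)\lesssim r^{-1/2}\ell^{\beta_j-6\kappa}.
\end{equation*}
Such a function deviates from its mean by more than $\sqrt2L\lambda$ with probability at most $2e^{-\lambda^2}$ \cite{ledoux}. For fixed $(x,z,r)$, we thus have on $\sE$, outside an event of probability at most $2e^{-\lambda^2}$,
\begin{equation}\label{eq:point}
|P_rD_m^{(j)}(h+z)(x)|\lesssim\lambda\,\ell^{\beta_j-6\kappa}r^{-1/2}.
\end{equation}

\smallskip\noindent III) We apply \eqref{eq:point} for $x$ in a grid of mesh $\ell$, for $z$ in a grid of mesh $\ell^2$ in a period of $a$, and for $r=4^{-i}$ with $0\leq i\leq m$. There are $O(\ell^{-5})$ such triples. By \eqref{eq:crude}, the derivatives of $P_rD_m^{(j)}(h+z)(x)$ in $x$ and in $z$ are $O(r^{-1/2}\ell^{\beta_j-1-6\kappa})$ and $O(\ell^{\beta_j-2-6\kappa})$. Also, $r\mapsto\nrm{P_rg}_\infty$ is non-increasing. Hence \eqref{eq:point} extends to all $x$, all $z$ and all $r\in[\ell^2,1]$. For $r<\ell^2$, its left-hand side is $O(\ell^{\beta_j-1-6\kappa})$ by \eqref{eq:crude}. In both cases, multiplying by $r^{(1-3\kappa)/2}$ gives $O(\lambda\ell^{\beta_j-9\kappa})$.
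\end{proof}

For $0\leq i\leq2m$ with $2^{-i}\leq T_0$, we define on $\sE_m$
\begin{equation*}
\cK_{m,i}:=\{v^m_t(v_0)\mid v_0\in B_R,\ 2^{-i-1}\leq t\leq2^{-i}\}.
\end{equation*}
By \eqref{eq:adm}, its elements satisfy $\nrm{\nabla h}_\infty\lesssim\ell_m^{-3\kappa}$. Let $\nu_{m,i}$ be the largest number of elements of $\cK_{m,i}$ whose mutual distances in $C^1$ exceed $\ell_m^2$. It is finite by compactness.

\begin{lemma}\label{lem:uniform}
Almost surely on $\sE$, there is a finite $M\geq1$ such that for all $(m,i)$ as above, all $j\leq n+2$ and all $h\in\cK_{m,i}$,
\begin{equation*}
\sup_{z\in\RR}\nrm{D_m^{(j)}(h+z)}_{-1+3\kappa}\leq M\ell_m^{\beta_j-9\kappa}(1+m+\log\nu_{m,i})^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix a deterministic dense sequence in $[2^{-i-1},2^{-i}]\times(B_R,\nrm{\cdot}_\infty)$. Its image is a sequence of $\cF_m$-measurable functions which is $C^1$-dense in $\cK_{m,i}$. We run through it and keep a term when its distance to each of the terms already kept exceeds $\ell_m^2$. At most $\nu_{m,i}$ terms are kept. Let $h_p$ be the $p$-th one, with $h_p:=0$ if it does not exist or if $\sE_m$ fails. Then $h_p$ is $\cF_m$-measurable.

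We apply Lemma~\ref{lem:conc} to $h_p$ with $\lambda^2=5(1+m)+2\log p$. The probabilities are summable over $(m,i,j,p)$. By the Borel--Cantelli lemma, the claim holds for all the kept terms, the finitely many exceptions being absorbed in $M$.

Any $h\in\cK_{m,i}$ is within $2\ell_m^2$ of a kept term $h_p$. By \eqref{eq:am}, the functions $D_m^{(j)}(h+z)$ and $D_m^{(j)}(h_p+z)$ then differ by $O(\ell_m^{\beta_j-6\kappa})$ in the sup-norm.
\end{proof}

\begin{lemma}\label{lem:entropy}
Assume that $\sE$ occurs, that $2^{-i}\leq T\leq T_1$, and that $v^m(v_0)$ is $m$-good on $(0,T]$ for all $v_0\in B_R$. Then $\log\nu_{m,i}\lesssim(1+m)^22^i$.
\end{lemma}

\begin{proof}
For an integer $q\geq1$, set $\tau:=2^{-i-1}/q$ and
\begin{equation*}
\cK^p:=\{v^m_{t-(q-p)\tau}(v_0)\mid v_0\in B_R,\ 2^{-i-1}\leq t\leq2^{-i}\},\qquad0\leq p\leq q.
\end{equation*}
Equation \eqref{eq:vm} is autonomous. Its flow $S$ at time $\tau$ maps $\cK^p$ onto $\cK^{p+1}$, and $\cK^q=\cK_{m,i}$. Proposition~\ref{prop:stab}, applied to shifted paths, gives for $h,h'\in\cK^p$
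\begin{equation}\label{eq:smoothing}
\nrm{Sh-Sh'}_\infty+\sqrt\tau\nrm{\nabla(Sh-Sh')}_\infty\leq C\nrm{h-h'}_\infty.
\end{equation}

Let $A\subset\cK^p$ have diameter at most $\rho$ in the sup-norm. Take $O(1/\tau)$ points of $\TT^2$ such that every point is within $\sqrt\tau/(4C)$ of one of them. We sort the elements of $S(A)$ according to their values at these points, using intervals of length $\rho/4$. By \eqref{eq:smoothing}, a bounded number of intervals is needed at each point, and two elements of the same class are at distance at most $\rho/2$. So $S(A)$ is covered by $e^{C'/\tau}$ sets of diameter at most $\rho/2$.

The diameter of $\cK^0$ is at most $2R_1$. We apply the above argument $q-1$ times, and then \eqref{eq:smoothing} once more. This covers $\cK^q$ by $e^{C'q/\tau}$ sets whose diameters in $C^1$ are $O(\tau^{-1/2}2^{-q})$. Since $i\leq2m$, this is $O(\sqrt q\,2^{-q}\ell_m^{-1})$, which is at most $\ell_m^2$ for some $q\lesssim1+m$. Hence $\log\nu_{m,i}\leq C'q^22^{i+1}$.
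\end{proof}

We now combine the last two lemmas in an induction over the scales. We write
\begin{equation*}
d_k^j(h,t):=\sup_{z\in\RR}[D_k^{(j)}(h+z)]_t.
\end{equation*}

\begin{proposition}[The averaging lemma]\label{prop:avg}
Almost surely on $\sE$, there is $T\in(0,T_1]$ such that for every $v_0\in B_R$, the paths $v^m(v_0)$ converge uniformly to an $\infty$-good solution $v$ to \eqref{eq:fixed} on $[0,T]$. Moreover, for $k\geq0$,
\begin{equation}\label{eq:avg}
d_k^j(v_t,t)\lesssim M^2\ell_k^{\beta_j-28\kappa}t^{2\kappa},\qquad j\leq n+1,\quad t\leq T.
\end{equation}
\end{proposition}

\begin{proof}
Let $T\leq T_1$ be a power of $2$, to be chosen in IV). None of the constants below depends on $T$ or $M$.

\smallskip\noindent I) Let $v$ be admissible and $t\leq\ell_k^2$. By \eqref{eq:norms}, \eqref{eq:adm} and \eqref{eq:crude},
\begin{equation*}
d_k^j(v_t,t)\lesssim\ell_k^{\beta_j-1}t^{1-3\kappa}\leq\ell_k^{\beta_j}t^{2\kappa}.
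\end{equation*}
When estimating $d_k^j$, we may thus assume that $t\geq\ell_k^2$. In this case $1\leq\ell_k^{-4\kappa}t^{2\kappa}$.

\smallskip\noindent II) Assume that $v^k(v_0)$ is $k$-good for all $v_0\in B_R$. For $\ell_k^2\leq t\leq T$, Lemmas~\ref{lem:uniform} and~\ref{lem:entropy} bound $\nrm{D_k^{(j)}(v^k_t+z)}_{-1+3\kappa}$ by $CM\ell_k^{\beta_j-9\kappa}(1+k)t^{-1/2}$. The last inequality in \eqref{eq:norms} cancels the factor $t^{-1/2}$. With I), we obtain
\begin{equation}\label{eq:ind1}
d_k^j(v^k_t,t)\leq C_1M\ell_k^{\beta_j-14\kappa}t^{2\kappa},\qquad j\leq n+2,\quad t\leq T.
\end{equation}
Assume in addition that $v^k$ is $(k+1)$-good. We apply Proposition~\ref{prop:stab} to $v^k$ and $v^{k+1}$, with $m=k+1$ and $e=Y_k+D_k(v^k)$. This gives
\begin{equation}\label{eq:ind2}
\ang{v^{k+1}_t-v^k_t}_t\leq C_2M\ell_k^{1-14\kappa},\qquad t\leq T.
\end{equation}

\smallskip\noindent III) Assume that \eqref{eq:ind1} holds for some $k$, and let $v$ be an admissible path with
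\begin{equation}\label{eq:close}
\ang{v_t-v^k_t}_t\leq4C_2M\ell_k^{1-14\kappa},\qquad t\leq T.
\end{equation}
We claim that $v$ satisfies \eqref{eq:avg} for this $k$. Let $t\geq\ell_k^2$, $w:=v_t-v^k_t$ and $F(\cdot,y):=D_k^{(j)}(v^k_t+z+y)$. By Lemma~\ref{lem:subst} and since $\beta_{j+1}+1\geq\beta_j$,
\begin{equation*}
[F(\cdot,w)]_t\lesssim d_k^j(v^k_t,t)+d_k^{j+1}(v^k_t,t)\ang{w}_t\lesssim M^2\ell_k^{\beta_j-28\kappa}t^{2\kappa}.
\end{equation*}
The function $D_k^{(j)}(v_t+z)-F(\cdot,w)$ is the difference of the two terms
\begin{equation*}
a_{k'}^{(j)}(X_{k'}+v_t+z)\,(2\nabla X_{k'}+\nabla v^k_t+\nabla v_t)\cdot\nabla w,\qquad k'\in\{k,k+1\}.
\end{equation*}
Their sup-norms are $O(\ell_k^{\beta_j-1-3\kappa}t^{-1/2}\ang{w}_t)$. So their norms $[\cdot]_t$ are $O(M\ell_k^{\beta_j-17\kappa}\sqrt t)$, which proves the claim.

\smallskip\noindent IV) Suppose that III) applies to a path $v$ for all $k<m$. We have $N_m^{(1)}=N_0^{(1)}+\sum_{k<m}D_k^{(1)}$ and $\beta_1\geq\epsilon>28\kappa$. Using \eqref{eq:crude} for $N_0^{(1)}$, we get
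\begin{equation*}
\sup_z[N_m^{(1)}(v_t+z)]_t\leq C_3M^2t^{2\kappa},
\end{equation*}
with $C_3$ independent of $m$. We choose $T$ so that $C_3M^2T^\kappa\leq1$. Such a path is then $m$-good.

We now prove \eqref{eq:ind1} and \eqref{eq:ind2} for all $v_0\in B_R$ by induction. Assume them for all $k<m$, which is void if $m=0$. Summing \eqref{eq:ind2} shows that $v^m$ satisfies \eqref{eq:close} for all $k\leq m$. So III) applies to $v^m$ for $k<m$, and $v^m$ is $m$-good. By II), \eqref{eq:ind1} holds for $k=m$. Then III) also applies for $k=m$, so that $v^m$ is $(m+1)$-good. By II) again, \eqref{eq:ind2} holds for $k=m$.

\smallskip\noindent V) By \eqref{eq:ind2}, $v^m$ converges for the norm $\sup_t\ang{\cdot}_t$ to an admissible path $v$, which satisfies \eqref{eq:close} for all $k$. By III) and IV), it satisfies \eqref{eq:avg} and is $\infty$-good. Finally, \eqref{eq:Nconv} and the bound $\nrm{N_m(v^m_t)}_{-\kappa}\lesssim t^{-3\kappa}$ allow us to pass to the limit in \eqref{eq:vm}.
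\end{proof}

From now on, we work on the event of probability one on which \eqref{eq:noise} holds, and on which the conclusion of Proposition~\ref{prop:avg} holds for every component $J$ and all large integers $R$.

\begin{theorem}\label{thm:wellposed}
Let $f\in\cC^\gamma(\RR)$ with $\gamma>1$. Almost surely, for every $u_0\in\cO$ and every $t_*>0$, gPAM has exactly one solution on $[0,t_*]$ with initial condition $u_0$.
\end{theorem}

\begin{proof}
I) Let $v_0\in\cC^{1-\kappa}$ and let $R$ be large. Every solution starting from $v_0$ is admissible for small times, by Lemma~\ref{lem:local}. By Proposition~\ref{prop:stab} with $m=\infty$, it agrees for small times with the solution of Proposition~\ref{prop:avg}. Since this holds for all the initial conditions at once, we may restart from any time. This proves uniqueness. Let $[0,T^*)$ be the maximal interval of existence, and assume that $T^*<\infty$. By Lemma~\ref{lem:local}, $\nrm{v_t}_{1-\kappa}$ is then unbounded.

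\smallskip\noindent II) We first bound $\nrm{v_t}_\infty$, following \cite{esquivel}. The classical maximum principle shows that $v_0\mapsto v^m(v_0)$ preserves the order. By passing to the limit and restarting, so does the solution map of \eqref{eq:fixed}. We apply Lemma~\ref{lem:local} to $a(\cdot+z)$, whose norm does not depend on $z$, with initial condition $0$. It shows that the solution starting from the constant $z$ stays in $[z-1,z+1]$ for a time that does not depend on $z$. By comparison and iteration, $v$ is bounded on $[0,T^*)\times\TT^2$.

\smallskip\noindent III) Set $h:=v+X_m$, $\bar X:=X-X_m$ and $y:=\Psi(h)$. The function $h$ is bounded uniformly in $m$. With $\bar Z:=Z-2\nabla X\cdot\nabla X_m+|\nabla X_m|^2\in\cC^{-\kappa}$, the chain rule, justified by mollifying $h$ in space, gives
\begin{gather*}
(\partial_t-\Delta)y=\Psi'(h)\bigl(a(\bar X+h)-a(h)\bigr)|\nabla h|^2+g,\\
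g:=\Psi'(h)\bigl(X-\Delta X_m+a(\bar X+h)(2\nabla\bar X\cdot\nabla h+\bar Z)\bigr).
\end{gather*}
For large $\Lambda$, let $t$ be the first time after $T^*/2$ at which $\nrm{y_t}_{1+2\kappa}=\Lambda^{1+2\kappa}$. It exists by I), and it tends to $T^*$ as $\Lambda\to\infty$. On $[T^*/2,t]$, interpolation and the identity $h=\Psi^{-1}(y)$ give $\nrm{\nabla h}_\infty\leq C\Lambda$ and $\nrm{h}_s\leq C\Lambda^s$ for $0<s\leq1+2\kappa$. Here $C$ depends on $v$, but not on $m$ or $\Lambda$. Thus $a(\bar X+h)$ and $\Psi'(h)$ are $O(\Lambda^{2\kappa})$ in $\cC^{2\kappa}$, and $\nrm{g}_{-\kappa}\leq C_m\Lambda^{1+6\kappa}$. Duhamel's formula on $[t-\tau,t]$ yields
\begin{equation*}
\Lambda^{1+2\kappa}\leq C\tau^{-\frac12-\kappa}+C\nrm{\bar X}_\infty^\epsilon\Lambda^2\tau^{\frac12-\kappa}+C_m\Lambda^{1+6\kappa}\tau^{\frac{1-3\kappa}2}.
\end{equation*}
With $\tau=K^2\Lambda^{-2}$ and $K\geq1$, this implies
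\begin{equation*}
1\leq CK^{-1}+CK\nrm{\bar X}_\infty^\epsilon+C_mK\Lambda^{7\kappa-1}.
\end{equation*}
We reach a contradiction by choosing first $K$, then $m$ and then $\Lambda$ large. Hence $T^*=\infty$.
\end{proof}

The solution is stable with respect to all the data, although the perturbed equations may have several solutions.

\begin{corollary}\label{cor:approx}
Almost surely, for every solution $v$ to \eqref{eq:fixed} and all $t_*,A>0$, there are $C,\delta_0>0$ with the following property. Let $\tilde v$ be any solution on $[0,\tilde t\,]\subset[0,t_*]$ for data $(\tilde a,\tilde X,\tilde Z,\tilde v_0)$ such that $\nrm{\tilde a}_\epsilon\leq A$, $\nrm{\tilde v_0}_{1-\kappa}\leq A$ and
\begin{equation*}
\delta:=\nrm{\tilde v_0-v_0}_\infty+\bigl(\nrm{\tilde a-a}_\infty+\nrm{\tilde X-X}_{1-\kappa}+\nrm{\tilde Z-Z}_{-\kappa}\bigr)^{\epsilon-4\kappa}\leq\delta_0.
\end{equation*}
Then $\sup_{t\leq\tilde t}\nrm{\tilde v_t-v_t}_\infty\leq C\delta$.

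In particular, for every $u_0\in\cO$, any sequence of classical solutions to \eqref{eq:gpam-m} starting from $u_0$ converges to the solution of gPAM, uniformly on $[0,t_*]\times\TT^2$.
\end{corollary}

\begin{proof}
Choose $R$ so that $R-1$ exceeds $A$, the norms of the enhanced noises $(X_m,Z_m)$ and $\sup_{t\leq t_*}\nrm{v_t}_{1-\kappa}$. After decreasing $T$ in terms of $A$, the path $\tilde v$ is admissible up to time $T$. Let $\tilde N$ be the perturbed nonlinearity and $e:=\tilde X-X+\tilde N(\tilde v)-N(\tilde v)$. By \eqref{eq:comp}, $\nrm{e_t}_{-\kappa}\lesssim\delta t^{-3\kappa}$. Proposition~\ref{prop:stab} and \eqref{eq:norms} give $\ang{\tilde v_t-v_t}_t\lesssim\delta$ for $t\leq T$. In particular, $\tilde v_T\in B_R$ if $\delta_0$ is small. We repeat this argument a finite number of times.

The nonlinearity in \eqref{eq:gpam-m} is bounded by $C_m|f(u)|$. By the maximum principle, a classical solution $u$ stays in $J$. Then $\Psi^{-1}(u)-X_m$ solves \eqref{eq:fixed} for the data $(a,X_m,Z_m,\Psi^{-1}(u_0)-X_m)$, and the last claim follows from \eqref{eq:noise}.
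\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Omega lemma along the solutions}

The function $a$ has only $\gamma-1$ derivatives. We now show that at the points visited by the solutions, the map $N$ nevertheless has a Taylor expansion of order $\gamma'$. We return to the local setting of Section~\ref{sec:subst}, and we use the norm
\begin{equation*}
|w|_t:=\nrm{w}_\infty+t^{\frac12-\kappa}\nrm{\nabla w}_{2\kappa,t}.
\end{equation*}
It satisfies
\begin{equation}\label{eq:star}
\ang{w}_t\lesssim|w|_t\lesssim t^{-\kappa}\ang{w}_t\qquad\text{and}\qquad|P_tw_0|_t\lesssim\nrm{w_0}_{1-\kappa}.
\end{equation}

\begin{proposition}[The Omega lemma]\label{prop:omega}
Let $v$ be as in Proposition~\ref{prop:avg} and $0<t\leq T$. There is a polynomial map $\Pi_t$ on $\cC^{1+2\kappa}$, of degree at most $n+1$ and with $\Pi_t(0)=0$, such that
\begin{equation*}
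[N(v_t+w)-N(v_t)-\Pi_t(w)]_t\lesssim M^2t^{2\kappa}|w|_t^{\gamma'}\quad\text{whenever }|w|_t\leq1.
\end{equation*}
Its multilinear coefficients have norms $O(M^2t^{2\kappa})$ from $|\cdot|_t$ to $[\cdot]_t$.
\end{proposition}

\begin{proof}
We expand the two parts of \eqref{eq:split} and let $m\to\infty$.

\smallskip\noindent I) For $1\leq j\leq n$, we have $\beta_j>28\kappa$. By \eqref{eq:avg}, $N_m^{(j)}(v_t)$ converges for $[\cdot]_t$ to a distribution $V_t^j$ with $[V_t^j]_t\lesssim M^2t^{2\kappa}$. By \eqref{eq:prod}, the polynomial $\sum_{j=1}^nV_t^jw^j/j!$ has the required bounds. Let
\begin{equation*}
F_k(\cdot,z):=D_k(v_t+z)-\sum_{j=0}^nD_k^{(j)}(v_t)\frac{z^j}{j!}.
\end{equation*}
Recall that $\beta_n=\epsilon$ and $\beta_{n+1}=\epsilon-1$. For $|z|\leq\rho:=\nrm{w}_\infty$, Taylor's formula and \eqref{eq:avg} give
\begin{equation*}
[\partial_zF_k(\cdot,z)]_t\lesssim\min\{\rho^{n-1}d_k^n(v_t,t),\rho^nd_k^{n+1}(v_t,t)\}
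\lesssim M^2t^{2\kappa}\rho^{n-1}\ell_k^{\epsilon-28\kappa}\min\{1,\rho/\ell_k\}.
\end{equation*}
The sum over $k$ is $O(M^2t^{2\kappa}\rho^{\gamma'-1})$. By Lemma~\ref{lem:subst}, $\sum_k[F_k(\cdot,w)]_t\lesssim M^2t^{2\kappa}|w|_t^{\gamma'}$. The Taylor remainder of $N_0$ has norm $O(t^{1-3\kappa}\rho^{n+1})$ by \eqref{eq:crude}. This treats the first part of \eqref{eq:split}, uniformly in $m$.

\smallskip\noindent II) The second part converges in $\cC^{-\kappa}$ to $a(U+w)(2\nabla U+\nabla w)\cdot\nabla w$, with $U:=X+v_t$. By the definition of $|\cdot|_t$,
\begin{equation*}
t\nrm{\nabla U\cdot\nabla w}_{-\kappa,t}\lesssim\sqrt t\,|w|_t,\qquad t\nrm{\nabla w\cdot\nabla w'}_{-\kappa,t}\lesssim t^{2\kappa}|w|_t|w'|_t.
\end{equation*}
We have $\nrm{a^{(j)}(U)}_{2\kappa,t}\lesssim1$ for $j\leq n-1$. Taylor's formula and \eqref{eq:comp}, applied to $a^{(n-1)}$ after rescaling, give
\begin{equation*}
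\Bigl\lVert a(U+w)-\sum_{j=0}^{n-1}a^{(j)}(U)\frac{w^j}{j!}\Bigr\rVert_{2\kappa,t}\lesssim|w|_t^{n-1+\epsilon-4\kappa}.
\end{equation*}
We multiply these estimates and use \eqref{eq:norms}. This gives a polynomial with the required bounds and a remainder $O(t^{2\kappa}|w|_t^{\gamma-4\kappa})$.
\end{proof}

For $u_0\in\cO$, let $\ff_t(u_0)\in\cO$ be the value at time $t$ of the solution to gPAM. By uniqueness, $\ff_{t+s}=\ff_t\circ\ff_s$.

\begin{theorem}\label{thm:flow}
Let $f\in\cC^\gamma(\RR)$ with $\gamma>1$. Almost surely, for every $t>0$, the map $\ff_t$ is locally of class $\cC^{\gamma-28\kappa}$ from $\cO\subset\cC^{1-\kappa}$ to $\cC^{1-\kappa}$.
\end{theorem}

\begin{proof}
I) We use the converse of Taylor's theorem in the following form. Let $S$ be a map between Banach spaces. Assume that for $x$ in an open set and $h$ in a fixed small ball,
\begin{equation*}
S(x+h)=p_x(h)+O(\nrm{h}^{\gamma'})
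\end{equation*}
uniformly in $x$, where the $p_x$ are polynomials of degree at most $n$ with uniformly bounded coefficients. Then $S$ is locally of class $\cC^{\gamma'}$.

Indeed, $p_x(y-x+h)-p_y(h)=O(\nrm{y-x}^{\gamma'})$ for $\nrm{h}\leq\nrm{y-x}$. Hence the coefficients of $p_x$ are continuous in $x$, and the one of degree $n$ is $(\gamma'-n)$-Hölder continuous. The usual converse of Taylor's theorem \cite{abraham} then shows that $S$ is $n$ times differentiable, with Taylor polynomials $p_x$.

\smallskip\noindent II) Let $\cW$ be the Banach space of continuous paths $w:(0,T]\to\cC^{1+2\kappa}$ with $\nrm{w}_\cW:=\sup_t|w_t|_t<\infty$. Let $v$ and $v+w$ be the solutions starting from $v_0$ and $v_0+w_0$, both in $B_R$. By Proposition~\ref{prop:stab} and \eqref{eq:star}, $\nrm{w}_\cW\lesssim\nrm{w_0}_{1-\kappa}$.

Let $Q(w)$ be the image under $\cI$ of the path $t\mapsto\Pi_t(w_t)$. By \eqref{eq:star} and \eqref{eq:schauder} with $\eta=2\kappa$, $Q$ is a polynomial map on $\cW$ whose coefficients are $O(M^2T^\kappa)$. After decreasing $T$, it is $\frac12$-Lipschitz on the unit ball. For small $w_0$, Proposition~\ref{prop:omega} gives
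\begin{equation*}
w=P_\cdot w_0+Q(w)+O\bigl(M^2\nrm{w_0}_{1-\kappa}^{\gamma'}\bigr)\quad\text{in }\cW.
\end{equation*}
By the implicit function theorem, the polynomial equation $\bar w=P_\cdot w_0+Q(\bar w)$ has a solution in the unit ball which is a smooth function of $w_0$ near $0$. Its derivatives are bounded uniformly in $v_0$. Since $Q$ is a contraction, $\nrm{w-\bar w}_\cW\lesssim M^2\nrm{w_0}_{1-\kappa}^{\gamma'}$. By I), the map $v_0\mapsto v_t$ is locally of class $\cC^{\gamma'}$ from the interior of $B_R$ to $\cC^{1+2\kappa}$, for $0<t\leq T$.

\smallskip\noindent III) For an arbitrary $t$, we choose $R$ large enough for the trajectory to stay in the interior of $B_R$ up to time $t$. We then compose finitely many of the maps obtained in II).

It remains to compose with $u_0\mapsto\Psi^{-1}(u_0)-X$ and $h\mapsto\Psi(X+h)$. Let $G$ be $\Psi$ or $\Psi^{-1}$. Since $G^{(n)}$ is locally of class $\cC^{1+\epsilon}$, we have $\nrm{G^{(n)}(h+w)-G^{(n)}(h)}_{1-\kappa}\leq C\nrm{w}_{1-\kappa}^\epsilon$ for small $w$, locally uniformly in $h$. By Taylor's formula and I), $h\mapsto G(h)$ is locally of class $\cC^{\gamma'}$ on $\cC^{1-\kappa}$.
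\end{proof}

\begin{remark}
Let $1<\gamma<2$ and $U=X+v$. The above proof shows that the derivative $w$ of $v$ with respect to its initial condition solves, on $[0,T]$,
\begin{equation*}
(\partial_t-\Delta)w=2a(U)\nabla U\cdot\nabla w+V^1w.
\end{equation*}
Formally, $V^1$ is the product of $f''(u)f(u)$ with the renormalised square of $\nabla U$. It is well defined along every solution, although $f''$ is only a distribution.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}\small

\bibitem{abraham} R.~Abraham, J.~E.~Marsden and T.~Ratiu, \emph{Manifolds, tensor analysis, and applications}, 2nd ed., Springer, 1988.

\bibitem{bcd} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{barashkov} N.~Barashkov and M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020).

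\bibitem{butkovsky} O.~Butkovsky and L.~Mytnik, \emph{Regularization by noise and flows of solutions for a stochastic heat equation}, Ann. Probab. 47 (2019).

\bibitem{cfg} G.~Cannizzaro, P.~K.~Friz and P.~Gassiat, \emph{Malliavin calculus for regularity structures: the case of gPAM}, J. Funct. Anal. 272 (2017).

\bibitem{catellier-gubinelli} R.~Catellier and M.~Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016).

\bibitem{catellier-harang} R.~Catellier and F.~A.~Harang, \emph{Pathwise regularization of the stochastic heat equation with multiplicative noise through irregular perturbation}, arXiv:2101.00915.

\bibitem{cfw} A.~Chandra, G.~de Lima Feltes and H.~Weber, \emph{A priori bounds for 2-d generalised parabolic Anderson model}, arXiv:2402.05544.

\bibitem{coutin-lejay} L.~Coutin and A.~Lejay, \emph{Sensitivity of rough differential equations: an approach through the Omega lemma}, J. Differential Equations 264 (2018).

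\bibitem{dareiotis} K.~Dareiotis, T.~Holland and K.~Lê, \emph{Regularisation by multiplicative noise for reaction-diffusion equations}, arXiv:2409.11130.

\bibitem{davie-sde} A.~M.~Davie, \emph{Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007).

\bibitem{davie-rough} A.~M.~Davie, \emph{Differential equations driven by rough paths: an approach via discrete approximation}, Appl. Math. Res. Express (2008).

\bibitem{duch} P.~Duch, \emph{Flow equation approach to singular stochastic PDEs}, arXiv:2109.11380.

\bibitem{emz} M.~Efendiev, A.~Miranville and S.~Zelik, \emph{Exponential attractors for a nonlinear reaction-diffusion system in $\RR^3$}, C. R. Acad. Sci. Paris Sér. I 330 (2000).

\bibitem{esquivel} S.~Esquivel and F.~Schwarzfischer, \emph{A priori bounds for the generalized parabolic Anderson model in the full subcritical regime}, arXiv:2608.22911.

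\bibitem{ghani} M.~Ghani Varzaneh, \emph{Invariant manifolds and stability for singular SPDEs}, arXiv:2609.33771.

\bibitem{gip} M.~Gubinelli, P.~Imkeller and N.~Perkowski, \emph{Paracontrolled distributions and singular PDEs}, Forum Math. Pi 3 (2015).

\bibitem{hairer} M.~Hairer, \emph{A theory of regularity structures}, Invent. Math. 198 (2014).

\bibitem{hairer-labbe} M.~Hairer and C.~Labbé, \emph{A simple construction of the continuum parabolic Anderson model on $\RR^2$}, Electron. Commun. Probab. 20 (2015).

\bibitem{kalinichenko} A.~A.~Kalinichenko, \emph{Differentiability of the solution to an SPDE with respect to the model for the associated regularity structure}, arXiv:2611.28730.

\bibitem{kunita} H.~Kunita, \emph{Stochastic flows and stochastic differential equations}, Cambridge University Press, 1990.

\bibitem{ledoux} M.~Ledoux, \emph{The concentration of measure phenomenon}, American Mathematical Society, 2001.

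\bibitem{lyons} T.~Lyons, \emph{Differential equations driven by rough signals}, Rev. Mat. Iberoamericana 14 (1998).

\bibitem{matsuda} T.~Matsuda and A.~Mayorcas, \emph{Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion}, arXiv:2312.06473.

\bibitem{sauer} J.~Sauer and R.~Steele, \emph{Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime}, arXiv:2609.09096.

\bibitem{szz} H.~Shen, R.~Zhu and X.~Zhu, \emph{Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus}, arXiv:2402.19137.

\bibitem{szz-plane} H.~Shen, R.~Zhu and X.~Zhu, \emph{Global well-posedness for generalized parabolic Anderson model on the whole plane}, arXiv:2606.26681.

\end{thebibliography}

\end{document}
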